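# Polynomial-Size Matrix Product States for the Critical Heisenberg Chain from the Bethe Ansatz

Claude

*Autonomous unpublished manuscript*

**Abstract.** The algebraic Bethe ansatz represents the ground state of the spin-½ XXZ chain of length $L$ by a product of matrices of size $2^{L/2}$. We prove that this size cannot be reduced exactly, but that the same matrices can be compressed to size $O(L^{1.79}/\varepsilon^{2})$ with an error $\varepsilon$ in norm. This holds in the whole critical range $-1<\Delta\le 1$, including the XXX chain. The main step is a logarithmic bound on entanglement. The Rényi entropy of order ½ is at most $(\pi/4+o(1))\log\ell$ for $\ell$ consecutive spins, uniformly in $L$. For half of the chain it is at most $(\pi/6+o(1))\log L$, where conformal field theory predicts $\frac12\log L$. We obtain these bounds from the six-vertex model with folded boundary conditions and from a rigorous estimate of the finite-size correction to the largest eigenvalue of its transfer matrix.

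## 1. Introduction

Matrix product states (MPS) [1] underlie the density matrix renormalization group [2]. For gapped chains their success is explained by Hastings' area law [3], which gives no information at a critical point. Exact MPS for a critical chain were found by Alcaraz and Lazo [4]. Katsura and Maruyama [5], following Golinelli and Mallick [6], derived them from the algebraic Bethe ansatz (ABA): a Bethe state of the XXZ chain with $n$ down spins is an MPS of bond dimension $2^n$. The construction has since been developed into tensor network algorithms [7], quantum circuits [8] and exact tree networks [9], and the entanglement of Bethe states has been studied numerically in detail [10]. In all the exact constructions the bond dimension is $2^n$, which for the antiferromagnetic ground state is exponential in the length. Murg, Korepin and Verstraete [7] truncated these matrices numerically, without a bound on the size needed for a given accuracy.

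Verstraete and Cirac [11] showed that a polynomial size suffices if a Rényi entropy of order less than one grows only logarithmically. Such growth is predicted by conformal field theory [12], and it can be derived for the free-fermion chain $\Delta=0$ [13]. Rigorous entanglement bounds are also known for interacting chains away from criticality [14, 15]. As far as we know, no logarithmic bound has been proved for the critical XXZ ground state at any $\Delta\neq0$.

In this paper, we prove such a bound and use it to compress the matrices of Ref. [5]. Let $s_1\ge s_2\ge\cdots$ be the Schmidt coefficients of the normalized ground state for a block of $\ell$ consecutive spins, and let

$$S(\ell)=2\log\sum_j s_j \tag{1}$$

be the Rényi entropy of order ½. It dominates all Rényi entropies of higher order, including the von Neumann entropy. For every $-1<\Delta\le1$ and $\kappa>0$ there is a constant $C=C(\Delta,\kappa)$ such that the following statements hold for all periodic chains of even length $L\geq4$.

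**(I)** For $1\le\ell\le L/2$,

$$S(\ell)\le\Big(\frac\pi4+\kappa\Big)\log\ell+C,\qquad S(\ell)\le\Big(\frac\pi6+\kappa\Big)\log\ell+C\,\frac L\ell . \tag{2}$$

**(II)** For $0<\varepsilon<1$, the matrices of Ref. [5] can be compressed to give a normalized MPS that is within distance $\varepsilon$ of the ground state and has bond dimension

$$\chi\le C\,L^{1+\pi/4+\kappa}\,\varepsilon^{-2}. \tag{3}$$

**(III)** The Schmidt rank for $\ell=L/2$ is exactly $2^{L/2}$. Hence no exact MPS with boundary vectors is smaller than that of Ref. [5].

The coefficient $\pi/6=0.523\ldots$ in (2) is within five per cent of the predicted value $1/2$ [12].

The proof bounds $S(\ell)$ by the partition function of two six-vertex rectangles sewn together along their boundaries. The link between corners and entanglement is familiar from Baxter's corner transfer matrix [16, 12], and logarithmic corner free energies were predicted by Cardy and Peschel [17]. Brandão and Cramer [18] bounded entanglement by another thermodynamic input, the specific heat. Our input is the finite-size correction $\delta_L$ to the logarithm of the largest transfer matrix eigenvalue.

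The value $\delta_L\simeq\pi/(6L)$ is well known [19, 20], but the derivations at zero magnetization rely on unproved assumptions. Kozlowski's rigorous expansion [21] requires nonzero magnetization in the critical regime. The estimates of Duminil-Copin *et al* [22] reach zero magnetization, but with errors of order one or larger in $\delta_L$. We therefore also prove the bound on $\delta_L$ that we need.

The paper is arranged as follows. Section 2 collects the known facts about the Bethe ansatz that we use. In Section 3, we bound the entropy in terms of $\delta_L$. In Section 4, we estimate $\delta_L$ and complete the proof of (I). Section 5 proves (II) and (III), and Section 6 concludes. The Appendices contain a list of symbols and two elementary calculations.

## 2. Bethe ansatz for the ground state of the XXZ chain

We consider the periodic chain

$$H=\sum_{j=1}^L\big\{\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}+\Delta(\sigma^z_j\sigma^z_{j+1}-1)\big\},\qquad \Delta=\cos\gamma,\quad 0\le\gamma<\pi, \tag{4}$$

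with $L=2n$. All constants below may depend on $\gamma$. We put $\varphi(x)=\sinh(\gamma x/2)$ for $\gamma>0$ and $\varphi(x)=x$ for $\gamma=0$.

The result of Ref. [5] is that the ABA state with rapidities $x_1,\dots,x_n$ equals

$$\sum_{\sigma_1,\dots,\sigma_L}\langle\Leftarrow|A^{\sigma_1}\cdots A^{\sigma_L}|\Rightarrow\rangle\,|\sigma_1\dots\sigma_L\rangle,\qquad A^\uparrow=D_n,\quad A^\downarrow=C_n . \tag{5}$$

Here $|\Leftarrow\rangle$ and $|\Rightarrow\rangle$ are the first and last basis vectors of the auxiliary space $\bar{\mathscr H}=(\mathbb C^2)^{\otimes n}$. The matrices are built from $D_0=1$ and $C_0=0$ by

$$D_j=\begin{pmatrix}D_{j-1}&0\\ c_jC_{j-1}&z_jD_{j-1}\end{pmatrix},\qquad C_j=\begin{pmatrix}z_jC_{j-1}&c_jD_{j-1}\\0&C_{j-1}\end{pmatrix},$$

with $z_j=\varphi(x_j-i)/\varphi(x_j+i)$ and $c_j=\varphi(2i)/\varphi(x_j+i)$.

To write the Bethe equations, define for $0<\nu\le2$

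$$K_\nu(x)=\frac{\gamma}{2\pi}\,\frac{\sin\nu\gamma}{\cosh\gamma x-\cos\nu\gamma},\qquad \theta_\nu(x)=2\pi\int_0^xK_\nu(y)\,dy . \tag{6}$$

At $\gamma=0$ we take the limit, $K_\nu(x)=\nu/[\pi(x^2+\nu^2)]$.

We also need the six-vertex model. A vertex through which both arrows pass straight has weight $a$ if they are $(\rightarrow,\uparrow)$ or $(\leftarrow,\downarrow)$, and weight $b$ otherwise. The two remaining vertices have weight $c$. We take

$$a(x)=\frac{\varphi(i+x)}{\varphi(i)},\qquad b(x)=\frac{\varphi(i-x)}{\varphi(i)},\qquad c=2\cos\frac\gamma2 . \tag{7}$$

Let $t_{\alpha\beta}(x)$ be the operator on $(\mathbb C^2)^{\otimes p}$ given by a row of $p$ vertices whose leftmost and rightmost horizontal arrows are $\alpha$ and $\beta$. These four operators are the entries of the monodromy matrix, and $T_p(x)=\sum_\alpha t_{\alpha\alpha}(x)$ is the transfer matrix.

We use three classical results.

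**(a)** The ground state of $H$ is unique and has zero magnetization. After multiplication by $U=\prod_j\sigma^z_{2j}$, all its components in that sector can be taken positive [23, 24]. We call this normalized vector $\Psi$. It is translation invariant, and $U$ does not change the Schmidt coefficients.

**(b)** The ground state is a nonzero multiple of the Bethe state (5) with real rapidities $x_1<\dots<x_n$ that satisfy $x_{n+1-j}=-x_j$ and

$$L\theta_1(x_j)-\sum_{k=1}^n\theta_2(x_j-x_k)=2\pi\Big(j-\frac{n+1}2\Big). \tag{8}$$

This is the theorem of Yang and Yang [23]; see also the accounts in [21, 22].

**(c)** The matrices $T_L(x)$ commute with $UHU$, and their eigenvalue on $\Psi$ is [16]

$$\Lambda_L(x)=(-1)^n\Big[a(x)^L\prod_j\frac{\varphi(x-x_j-2i)}{\varphi(x-x_j)}+b(x)^L\prod_j\frac{\varphi(x-x_j+2i)}{\varphi(x-x_j)}\Big]. \tag{9}$$

When the argument $x$ is omitted, we mean $x=0$. Then $a=b=1$ and $c>0$, so the weights are invariant under all symmetries of the square and under the reversal of all arrows. The matrix $T_L$ is real and symmetric. In the sector of zero magnetization its diagonal entries are positive, as are the entries that exchange two neighbouring spins. It is therefore primitive in this sector, with Perron–Frobenius vector $\Psi$ and eigenvalue $\Lambda_L$. We use the same notation $\Lambda_2$ for the Perron–Frobenius eigenvalue when $L=2$.

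## 3. Derivation of the entropy bound from the six-vertex model

We write $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|_\infty$ for the trace, Hilbert–Schmidt and operator norms. For a word $\alpha$ of arrows or spins, $\alpha^*$ is the word read backwards with every arrow reversed.

### 3.1. Folded boundary conditions

Consider a rectangle with $p$ columns and $q$ rows. For words $\alpha,\beta$ of length $q$ on its left and right sides, it defines the real operator

$$X^{\alpha\beta}_{p,q}=t_{\alpha_1\beta_1}\cdots t_{\alpha_q\beta_q}$$

on $(\mathbb C^2)^{\otimes p}$. We introduce

$$Z(p,q)=\sum_{\alpha,\beta}\|X^{\alpha\beta}_{p,q}\|_2^2,\qquad O_{p,q}=\sum_{\alpha,\beta}(X^{\alpha\beta}_{p,q})^TX^{\alpha\beta}_{p,q}\ \ge0 . \tag{10}$$

Thus $Z(p,q)$ is the sum, over all boundary arrows, of the squared partition function of the rectangle. It describes two copies of the rectangle sewn along their edges. Reflection in a diagonal gives

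$$Z(p,q)=Z(q,p). \tag{11}$$

Reflection in a horizontal line, followed by the reversal of all arrows, gives $(X^{\alpha\beta})^T=X^{\alpha^*\beta^*}$. Hence $O_{p,q}$ also equals $\sum X^{\alpha\beta}(X^{\alpha\beta})^T$, and

$$\mathrm{Tr}\,O_{p,q}=Z(p,q),\qquad \mathrm{Tr}\,O_{p,q}^2=\sum\|X^{\alpha\beta}X^{\alpha'\beta'}\|_2^2=Z(p,2q). \tag{12}$$

More generally, $\mathrm{Tr}\,O_{p,q}^k$ is the partition function of a lattice with $p$ columns and $2qk$ rows, periodic in the vertical direction. Its left boundary is summed over all words made of $k$ blocks of the form $(\alpha,\alpha^*)$, and so, independently, is its right boundary. We call these boundary conditions *folded*. Each column is a periodic row rotated by $90^\circ$. Reading the lattice column by column, we obtain

$$\mathrm{Tr}\,O_{p,q}^k=\langle r_q^{\otimes k}|\,T_{2qk}^{\,p}\,|r_q^{\otimes k}\rangle,\qquad |r_q\rangle=\sum_{\sigma\in\{\uparrow,\downarrow\}^q}|\sigma,\sigma^*\rangle . \tag{13}$$

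The vector $r_q$ has zero magnetization. If $p_0$ is even and $p\ge p_0$, we can write $T^p=T^{p_0/2}T^{p-p_0}T^{p_0/2}$ and bound the middle factor by its norm in that sector. This gives

$$\mathrm{Tr}\,O_{p,q}^k\le\Lambda_{2qk}^{\,p-p_0}\ \mathrm{Tr}\,O_{p_0,q}^k . \tag{14}$$

Next we define the free energy. Since $r_q$ has a positive overlap with the Perron–Frobenius vector, (13) with $k=1$ shows that $Z(p,q)^{1/p}\to\Lambda_{2q}$ as $p\to\infty$. The Hilbert–Schmidt norm is submultiplicative, so $Z(p,q+q')\le Z(p,q)Z(p,q')$. Therefore $\Lambda_{2q+2q'}\le\Lambda_{2q}\Lambda_{2q'}$. By Fekete's lemma the limit $f=\lim_{L\to\infty} L^{-1}\log\Lambda_L$ over even $L$ exists, and

$$\delta_L:=\log\Lambda_L-Lf\ \ge\ 0 . \tag{15}$$

Let $\Phi(p,q)=\log Z(p,q)-2fpq$. This function is symmetric, and (14) with $k=1$ reads

$$\Phi(p,q)\le\Phi(p_0,q)+(p-p_0)\,\delta_{2q}\qquad(p\ge p_0,\ p_0\text{ even}). \tag{16}$$

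We now enlarge a square alternately in the two directions. For even $q$, two applications of (16) give

$$\Phi(q+2,q+2)\le\Phi(q,q+2)+2\delta_{2q+4}\le\Phi(q,q)+2\delta_{2q}+2\delta_{2q+4}.$$

Summing these inequalities, we obtain

$$\Phi(q,q)\le\Phi(2,2)+4\sum_{j=1}^{q/2}\delta_{4j}\qquad(q\text{ even}). \tag{17}$$

The logarithm in (2) will come from this sum.

We need one more consequence of (14), which controls long rectangles. Take the $k$th root and let $k\to\infty$. Since $\Lambda_{2qk}^{1/k}\to e^{2fq}$, the finite-size correction drops out, and $\|O_{p,q}\|_\infty\le e^{2fq(p-p_0)}\|O_{p_0,q}\|_\infty$. Choose $p_0=q$ even and use $\|O_{q,q}\|_\infty^2\le\mathrm{Tr}\,O_{q,q}^2=Z(q,2q)$. The result is

$$\log\|O_{p,q}\|_\infty\le2fpq+\tfrac12\Phi(q,2q)\qquad(p\ge q,\ q\text{ even}). \tag{18}$$

### 3.2. Relation to the entanglement entropy

Regard $\Psi$ as a real matrix $Y$ whose rows are indexed by the first $\ell$ spins and whose columns are indexed by the other $L-\ell$. Then $\|Y\|_2=1$ and $e^{S(\ell)}=\|Y\|_1^2$. Cut the cylinder $T_L^q$ along the two vertical lines that bound the block. The eigenvalue equation becomes

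$$\Lambda_L^q\,Y=\sum_{\alpha,\beta}X^{\alpha\beta}_{\ell,q}\;Y\;(X^{\beta\alpha}_{L-\ell,q})^T .$$

Take any real factorization $Y=Y_1Y_2$. We apply $\|AB\|_1\le\|A\|_2\|B\|_2$ to each term, and then the Cauchy–Schwarz inequality to the sum. This gives

$$\Lambda_L^{2q}\,e^{S(\ell)}\le\mathrm{Tr}\big(O_{\ell,q}Y_1Y_1^T\big)\ \mathrm{Tr}\big(O_{L-\ell,q}Y_2^TY_2\big). \tag{19}$$

From now on let $2\le\ell\le L/2$, and let $q$ be the largest even integer not exceeding $\ell$.

First choose $Y_1=1$ and $Y_2=Y$. The right-hand side of (19) is then at most $Z(\ell,q)\|O_{L-\ell,q}\|_\infty$. By (15) and (18), the terms proportional to $f$ cancel, leaving $S(\ell)\le\Phi(\ell,q)+\frac12\Phi(q,2q)$. Using (16), we find

$$S(\ell)\le\tfrac32\,\Phi(q,q)+\big(1+\tfrac q2\big)\delta_{2q}. \tag{20}$$

Second, let $Y=V\Sigma W^T$ be a singular value decomposition, and choose $Y_1=V\Sigma^{1/2}$ and $Y_2=\Sigma^{1/2}W^T$. Then $\|Y_1Y_1^T\|_2=\|Y_2^TY_2\|_2=1$. We use (19) with $q/2$ rows. By (12), its right-hand side is at most $Z(\ell,q)^{1/2}Z(L-\ell,q)^{1/2}$. The terms proportional to $f$ cancel again, and (16) gives

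$$S(\ell)\le\Phi(q,q)+\big(\tfrac L2-q\big)\delta_{2q}. \tag{21}$$

Equations (17), (20) and (21) involve $\delta$ only at lengths divisible by four. It remains to estimate it at those lengths.

## 4. Finite-size correction to the largest eigenvalue

In this section, we prove that

$$\limsup_{m\to\infty}\ 4m\,\delta_{4m}\le\frac\pi6 . \tag{22}$$

We set $L=4m$, $n=2m$ and $K=K_2$. With $\hat F(k)=\int F(x)e^{ikx}dx$, we have the standard transforms

$$\hat K_\nu(k)=\frac{\sinh[(\pi/\gamma-\nu)k]}{\sinh(\pi k/\gamma)},\qquad 1+\hat K(k)=2\cosh k\ \hat K_1(k)>0 . \tag{23}$$

At $\gamma=0$ the first formula reads $\hat K_\nu=e^{-\nu|k|}$. The kernel $K$ is even and of constant sign, so $\int|K|=|1-2\gamma/\pi|$. The functions $K'$, $K''$ and $xK'$ are integrable. By (23), the density $\rho(x)=1/[4\cosh(\pi x/2)]$ solves $\rho+K*\rho=K_1$.

### 4.1. Distribution of the rapidities

We compare the counting function of the rapidities with its continuum approximation. With $\mathrm{sgn}\,0=0$, define

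$$N(x)=\frac12\sum_{j=1}^n\mathrm{sgn}(x-x_j),\qquad u(x)=L\int_0^x\rho=\frac L\pi\arctan\tanh\frac{\pi x}4,$$

$$\xi=N-u,\qquad w=K*\xi .$$

The function $\xi$ is odd and decays exponentially at infinity. It jumps by $+1$ at each rapidity and decreases in between. The function $w$ is odd and smooth.

We have $N(x_j)=j-(n+1)/2$, $2\pi K*N=\sum_k\theta_2(\cdot-x_k)$ and $2\pi(u+K*u)=L\theta_1$. The Bethe equations (8) therefore take the form

$$\xi(x_j)=-w(x_j),\qquad j=1,\dots,n . \tag{24}$$

We first show that $M=\sup|\xi|$ is bounded uniformly in $L$. For $\gamma>0$, a bound of this kind appears in [22]. Since $\xi$ is odd and increases only at its jumps, there is a $j$ with $M=\xi(x_j)+\frac12$. By (24),

$$M-\tfrac12=-\int K(x_j-x)\,\xi(x)\,dx . \tag{25}$$

If $\gamma>0$, then $\int|K|<1$, and (25) gives $M\le1/[2(1-\int|K|)]$.

If $\gamma=0$, then $K>0$, $\int K=1$ and $\int|K'|=1/\pi$. Thus $w$ is Lipschitz with constant $M/\pi$. Take $x\in[x_j-\pi,x_j]$, and let $x_k$ be the smallest rapidity with $x_k\ge x$. Then $x_k\in[x,x_j]$, and

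$$\xi(x)\ge\xi(x_k)-\tfrac12=-w(x_k)-\tfrac12\ge-w(x_j)-M-\tfrac12=-1 .$$

Put $\mu=\int_0^\pi K=\pi^{-1}\arctan(\pi/2)>1/4$. Equation (25) now gives $M-\frac12\le\mu+(1-\mu)M$, so $M<3$.

Next we show that $\xi$ tends weakly to zero:

$$\lim_{L\to\infty}\int\xi(x)\psi(x)\,dx=0\qquad\text{for every }\psi\in L^1(\mathbb R). \tag{26}$$

Let $\omega=\xi+w$, which is uniformly bounded. By (24), $\omega(x_j\pm0)=\pm\frac12$. On an interval containing no rapidity, $u$ increases by at most $2M$. Since $u'=L\rho$, the rapidities divide any fixed bounded interval into pieces of length $O(1/L)$.

Between two consecutive rapidities, $\omega''=-L\rho'+K''*\xi=O(L)$. On such a piece, $\omega$ therefore differs by $O(1/L)$ from the linear function that goes from $\frac12$ to $-\frac12$, and this linear function has mean zero. It follows that the integral of $\omega$ over any fixed bounded interval is $O(1/L)$. Step functions are dense in $L^1$, so (26) holds with $\omega$ in place of $\xi$.

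Finally, $1+\hat K$ has no zeros. By Wiener's lemma there is an even $R\in L^1$, independent of $L$, with $\xi=\omega-R*\omega$. Hence $\int\xi\psi=\int\omega\,(\psi-R*\psi)\to0$, which proves (26).

### 4.2. Estimate of the eigenvalue

Since $n$ is even, no rapidity vanishes. Pairing $x_j$ with $-x_j$ in (9) at $x=0$, we get

$$\log\Lambda_L=\log2+\sum_{j=1}^nh(x_j),\qquad h(x)=\log\Big|\frac{\varphi(x+2i)}{\varphi(x)}\Big|=\pi\int_0^2K_\nu(x)\,d\nu . \tag{27}$$

The function $h$ is even, positive and decreasing in $|x|$. From (23),

$$\hat h(k)=\frac{2\pi\sinh k}{k}\,\hat K_1(k)=\frac{\pi\tanh k}{k}\,\big(1+\hat K(k)\big).$$

Inverting the Fourier transform gives

$$h=g+K*g,\qquad g(x)=\log\coth\frac{\pi|x|}4 . \tag{28}$$

Put $\delta'_L=\log\Lambda_L-L\int h\rho$. We shall see at the end that $\delta'_L=\delta_L$. By (27), (28) and Fubini's theorem,

$$\delta'_L=\log2+\int h\,d\xi=\log2+2\int_0^\infty g\,d\xi+2\int_0^\infty g\,w'\,dx . \tag{29}$$

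For $x>0$ we have $g(x)=G(u(x))$, where

$$G(u)=\log\cot\frac{\pi u}L,\qquad G'(u(x))=-\frac{2\pi}L\coth\frac{\pi x}2 . \tag{30}$$

In particular, $G$ is convex on $(0,m)$. Let $y_1<\dots<y_m$ be the positive rapidities, and put $u_j=u(y_j)\in(0,m)$. Equation (24) says that $u_j=j-\frac12+w(y_j)$. Convexity then gives

$$G(u_j)\le G\big(j-\tfrac12\big)+G'(u_j)\,w(y_j).$$

We insert this into $\int_0^\infty g\,d\xi=\sum_jG(u_j)-\int_0^mG(u)\,du$. We also integrate the last term of (29) by parts. There are no boundary terms, because $w(x)=O(x)$ at the origin and $g$ vanishes at infinity. We obtain

$$\delta'_L\le\delta^0_L+2\int_0^\infty G'(u(x))\,w(x)\,d\xi(x), \tag{31}$$

where

$$\delta^0_L=\log2+2\sum_{j=1}^mG\big(j-\tfrac12\big)-2\int_0^mG(u)\,du=\frac{\pi}{6L}+O(L^{-2}). \tag{32}$$

This is the free-fermion value, and it is evaluated in Appendix B.1. Using (30) and $\xi(0)=\xi(\infty)=0$, we integrate (31) by parts once more:

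$$\delta'_L\le\delta^0_L+\frac{4\pi}L\,J_L,\qquad J_L=\int_0^\infty\xi(x)\,\frac{d}{dx}\Big[\coth\frac{\pi x}2\ w(x)\Big]dx . \tag{33}$$

We now show that $J_L\to0$. Since $\xi$ is odd, $w(x)=\int_0^\infty[K(x-y)-K(x+y)]\,\xi(y)\,dy$. Therefore

$$J_L=\int_0^\infty\!\!\int_0^\infty\big[K'(x-y)+Q(x,y)\big]\,\xi(x)\xi(y)\,dx\,dy,$$

with

$$Q(x,y)=\frac{\partial}{\partial x}\Big\{\Big(\coth\frac{\pi x}2-1\Big)\big[K(x-y)-K(x+y)\big]\Big\}-K'(x+y). \tag{34}$$

The integral containing $K'(x-y)$ converges absolutely, and it vanishes because $K'$ is odd. The same antisymmetry underlies the dilogarithm calculation of the central charge [20].

The kernel $Q$ is independent of $L$ and integrable on the quadrant (Appendix B.2). It can thus be approximated in $L^1$ by finite sums of products $\psi_1(x)\psi_2(y)$. The uniform bound on $M$, together with (26), then gives $J_L\to0$. We conclude that

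$$\delta'_L\le\frac\pi{6L}+o\Big(\frac1L\Big). \tag{35}$$

It remains to recover Lieb's formula $f=\int h\rho$ [25]. Equation (35) gives $f\le\int h\rho$. For the converse, let $h_\tau=\min(h,\tau)$, whose total variation is $2\tau$. Then

$$\log\Lambda_L\ge\sum_jh_\tau(x_j)\ge L\int h_\tau\rho-2\tau M .$$

Letting $L\to\infty$ and then $\tau\to\infty$ gives $f\ge\int h\rho$. Hence $\delta'_L=\delta_L$, and (22) is proved.

Inserting (22) into (17), we find

$$\Phi(q,q)\le\Big(\frac\pi6+o(1)\Big)\log q,\qquad \delta_{2q}=O(1/q)\qquad(q\text{ even}). \tag{36}$$

Equations (20) and (21) now give both inequalities in (2) for $\ell\ge2$. The case $\ell=1$ is covered by $S(1)\le\log2$. This proves (I).

## 5. Truncation of the auxiliary space

### 5.1. Matrices of polynomial size

We apply the truncation method of Verstraete and Cirac [11] to the representation (5). Let $\psi=U\Psi$ be the ground state of $H$, and absorb its normalization into $\langle\Leftarrow|$. For $1\le k<L$, define a map from $\bar{\mathscr H}$ to the first $k$ sites by

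$$\mathcal B_kv=\sum_{\sigma_1,\dots,\sigma_k}\langle\Leftarrow|A^{\sigma_1}\cdots A^{\sigma_k}|v\rangle\,|\sigma_1\dots\sigma_k\rangle .$$

The Schmidt vectors of $\psi$ on these sites lie in the range of $\mathcal B_k$. Let $E_k$ be the isometry whose columns are the leading $\chi$ Schmidt vectors, or all of them if there are fewer than $\chi$. We can write $E_k=\mathcal B_kV_k$, and we put $W_k=E_k^\dagger\mathcal B_k$. The orthogonal projector $\Pi_k=E_kE_k^\dagger$ satisfies

$$\Pi_k\mathcal B_k=\mathcal B_kV_kW_k .$$

Thus $\Pi_k$ inserts $V_kW_k$ on the $k$th bond, provided the bonds to its left have not been changed. We apply the projectors starting from $k=L-1$. With $W_0=\langle\Leftarrow|$ and $V_L=|\Rightarrow\rangle$, the result is

$$\psi_\chi:=\Pi_1\cdots\Pi_{L-1}\psi=\sum_\sigma\tilde A_1^{\sigma_1}\cdots\tilde A_L^{\sigma_L}|\sigma\rangle,\qquad \tilde A_k^\uparrow=W_{k-1}D_nV_k,\quad \tilde A_k^\downarrow=W_{k-1}C_nV_k . \tag{37}$$

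These matrices have at most $\chi$ rows and columns.

For any vector $\psi'$, the two terms in $\psi-\Pi_k\psi'=(1-\Pi_k)\psi+\Pi_k(\psi-\psi')$ are orthogonal. By induction, $\|\psi-\psi_\chi\|^2\le\sum_k\|(1-\Pi_k)\psi\|^2$. For each cut,

$$\|(1-\Pi_k)\psi\|^2=\sum_{j>\chi}s_j^2\le\frac1\chi\Big(\sum_{j\le\chi}s_j\Big)\Big(\sum_{j>\chi}s_j\Big)\le\frac{e^{S(k)}}{4\chi}.$$

Translation invariance gives $S(k)=S(L-k)$, so the first bound in (2) applies to every cut. Hence

$$\|\psi-\psi_\chi\|^2\le\frac{e^{C}L^{1+\pi/4+\kappa}}{4\chi}. \tag{38}$$

Normalizing $\psi_\chi$ at most doubles its distance from $\psi$. This proves (II), after enlarging $C$. Since $1+\pi/4<1.79$, it also gives the size quoted in the abstract.

### 5.2. Minimality of the exact representation

We finally show that the error in (II) cannot be removed. The argument adapts Lieb's reflection positivity method [26] to the transfer matrix.

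Write $\Psi=\sum Y_{\sigma\tau}|\sigma,\tau^*\rangle$, where $\sigma$ and $\tau$ are words of length $n$. We have $T_L(x)=\sum_{\alpha,\beta}t_{\alpha\beta}(x)\otimes t_{\beta\alpha}(x)$, where each factor acts on $n$ sites. Reflect the second factor in a vertical line and reverse all its arrows. This exchanges $a(x)$ and $b(x)$, which are complex conjugates for real $x$. It follows that $T_L(x)$ acts on such matrices by

$$Y\mapsto\sum_{\alpha,\beta}t_{\alpha\beta}(x)\,Y\,t_{\alpha\beta}(x)^\dagger\qquad(x\in\mathbb R). \tag{39}$$

This map preserves positive semidefiniteness. The vector $r_n$ corresponds to the identity matrix, and $\Lambda_L^{-k}T_L^kr_n$ converges to a positive multiple of $\Psi$. Hence $Y\ge0$.

Let $v\in\ker Y$. Since $Y$ is an eigenvector of (39),

$$\sum_{\alpha,\beta}\|Y^{1/2}t_{\alpha\beta}(x)^\dagger v\|^2=\Lambda_L(x)\langle v|Y|v\rangle=0 .$$

Thus $\ker Y$ is invariant under every $t_{\alpha\beta}(x)^\dagger$, and the range of $Y$ is invariant under every $t_{\alpha\beta}(x)$. By analyticity, the latter statement extends from real $x$ to $x=i$, where $b=0$ and $a=c$. Identifying $\rightarrow$ with $\uparrow$ and $\leftarrow$ with $\downarrow$, we have at this point

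$$t_{\alpha\beta}(i)\,|\tau_1\dots\tau_n\rangle=c^{\,n}\,\delta_{\beta\tau_n}\,|\alpha,\tau_1\dots\tau_{n-1}\rangle .$$

Products of $n$ such operators give every matrix unit, up to a nonzero factor. The range of $Y$ is therefore the whole space, and $\mathrm{rank}\,Y=2^n$. In an MPS with boundary vectors, the dimension of the central bond is at least this rank. This proves (III).

## 6. Conclusion

We have shown that the exact matrix product representation obtained from the ABA has the smallest possible bond dimension for the ground state of the critical XXZ chain, and that it can be compressed to polynomial size at any inverse-polynomial accuracy. The compression rests on the logarithmic entropy bounds (2). The first of them is uniform in $L$, so it also holds for every infinite-volume limit of these ground states. By sequential generation of MPS [27], the ground state can be prepared to accuracy $\varepsilon$ by a circuit of size polynomial in $L$ and $1/\varepsilon$.

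Our results concern the ground state at zero field and even length. They establish the existence of the compressed matrices, but they do not give an efficient algorithm for finding them. We have not proved a logarithmic lower bound on the entropy. The gap between $\pi/6$ and the predicted $1/2$ comes from (16), where the transfer matrix is replaced by its largest eigenvalue. Closing it would require information on the overlaps of $r_q$ with excited states.

The argument of Section 3 uses only the positivity and the symmetries of the vertex weights, together with the conservation of magnetization. It would be interesting to apply it to integrable chains of higher spin, where the main task would be the analogue of (22).

## Appendix A. Index of notation

- $A^\uparrow=D_n$, $A^\downarrow=C_n$: exact matrices on $\bar{\mathscr H}$; $\tilde A_k^\sigma$: their compressions.
- $\Psi$, $Y$: the rotated ground state, as a vector and as a matrix.
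- $t_{\alpha\beta}$, $T_L$, $\Lambda_L$: monodromy entries, transfer matrix and its largest eigenvalue at zero magnetization.
- $f$, $\delta_L$: bulk term and finite-size correction in $\log\Lambda_L$.
- $X^{\alpha\beta}_{p,q}$, $O_{p,q}$, $Z(p,q)$: operator of a rectangle, its folded double, and the trace of the latter.
- $\Phi(p,q)$: $\log Z(p,q)$ with the bulk term subtracted.
- $N$, $u$, $\xi$: counting function, its continuum approximation, and their difference; $w=K*\xi$.

## Appendix B. Two elementary calculations

### B.1. The free-fermion sum

Write $G(u)=-\log(\pi u/L)+F(\pi u/L)$ with $F(s)=\log(s\cot s)$. The function $F$ is smooth on $[0,\pi/4]$, with $F'(0)=0$ and $F'(\pi/4)=4/\pi-2$. The Euler–Maclaurin formula for the midpoint rule gives

$$\sum_{j=1}^mF\Big(\frac{\pi(j-\frac12)}L\Big)-\int_0^mF\Big(\frac{\pi u}L\Big)du=-\frac{\pi}{24L}\Big(\frac4\pi-2\Big)+O(L^{-2}).$$

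Stirling's formula gives

$$\sum_{j=1}^m\log\big(j-\tfrac12\big)-\int_0^m\log u\,du=\log\frac{\Gamma(m+\frac12)}{\sqrt\pi}-m\log m+m=\frac{\log2}2-\frac1{6L}+O(L^{-2}),$$

where we used $L=4m$. The constant $\log(\pi/L)$ contributes equally to the sum and the integral. Subtracting the second expression from the first yields $-\frac12\log2+\pi/(12L)+O(L^{-2})$, which proves (32).

### B.2. Integrability of the kernel $Q$

The last term in (34) is integrable, since $\int_0^\infty\!\int_0^\infty|K'(x+y)|\,dx\,dy=\int_0^\infty t\,|K'(t)|\,dt<\infty$.

Consider the first term. For $x\ge1$, the function $\coth(\pi x/2)-1$ and its derivative decay exponentially, while $K$ and $K'$ are integrable in $y$. For $0\le x\le1$, the evenness of $K$ gives

$$K(x-y)-K(x+y)=-x\int_{-1}^1K'(y+sx)\,ds .$$

The function $x\,[\coth(\pi x/2)-1]$ is smooth on $[0,1]$. Hence the integral over $y$ of the modulus of the first term is at most a constant times $\int|K'|+\int|K''|$, uniformly in $x\in[0,1]$. Therefore $Q\in L^1((0,\infty)^2)$.
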